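\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amssymb,amsthm,amsmath}

\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Hol}{\mathrm{Holant}^{*}}
\newcommand{\FP}{\ensuremath{\mathrm{FP}}}
\newcommand{\numP}{\ensuremath{\mathrm{\#P}}}
\newcommand{\nCSP}{\ensuremath{\mathrm{\#CSP}}}
\newcommand{\nBIS}{\ensuremath{\mathrm{\#BIS}}}
\newcommand{\EQ}{\mathrm{EQ}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\title{The complexity of conservative Holant problems\\ on every finite domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

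\begin{document}
\maketitle

\begin{abstract}
We classify conservative counting problems in the Holant model, in which each variable occurs in two constraints and every unary function is available. This model contains conservative $\nCSP$. Dichotomies have been proved for domains of size two and three. We prove one for every finite domain and every finite set $\F$ of real algebraic functions, with no restriction on arity or symmetry. It extends to complex functions if $\F$ is closed under conjugation. We introduce the notion of a \emph{triangular} language. If $\F$ is triangular, then $\Hol(\F)$ is in \FP. Otherwise it is \numP-hard, and so is approximating the absolute value of the partition function within a constant factor. Exact and approximate counting therefore have the same boundary of tractability. The classification is effective.
\end{abstract}

\section{Introduction}

A Holant problem is specified by a finite domain $D$ and a finite set $\F$ of functions on $D$. An instance is a graph. Its edges are variables, and each vertex applies a function from $\F$ to its incident edges. The task is to sum, over all assignments of domain elements to the edges, the product of the values at the vertices.

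For example, take $D=\{0,1\}$ and the ternary function that equals $1$ when exactly one argument is $1$, and equals $0$ otherwise. Placing it at every vertex of a cubic graph counts perfect matchings, so on $K_4$ the answer is $3$. For another example, suppose that $\F$ contains the ternary equality function $\EQ_3$. A variable can then be copied as often as we wish, and we recover the weighted counting constraint satisfaction problem $\nCSP(\F)$.

A counting problem is \emph{conservative} if all unary weights may be used. Chen, Dyer, Goldberg, Jerrum, Lu, McQuillan and Richerby~\cite{CDG} classified the approximation of conservative $\nCSP$ with non-negative weights on every finite domain. They found a polynomial-time class, an NP-hard class, and a middle class lying between \nBIS{} and Boolean log-supermodular counting. Their theorem relies on non-negativity, and on the ability to copy variables. It also relies on an existing dichotomy for exact counting~\cite{CCL}.

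The conservative Holant problem, written $\Hol(\F)$, does not allow free copying, and here even exact counting has resisted classification. Cai, Lu and Xia settled the Boolean domain~\cite{CLX2}, and then the case of one symmetric ternary function on three elements~\cite{CLX3}. Liu, Fan and Cai treated restricted ternary functions on three and four elements~\cite{LFC}. Cai and Ihm classified sets of real symmetric functions on three elements~\cite{CI1}, and recently sets of complex-valued functions on three elements~\cite{CI2}. Approximation has been classified on the Boolean domain, by Yamakami for complex-weighted $\nCSP$~\cite{Yam} and by Backens and Goldberg for conservative Holant problems~\cite{BG}.

We give a classification for all finite domains (Theorem~\ref{thm:main}). It covers every finite set of real algebraic functions and, more generally, every finite set of algebraic functions closed under complex conjugation. To describe it, split the arguments of a function into three groups. Call the function a \emph{triangle} if, in suitable coordinates for each group, it is a product of three factors, one for each pair of groups. Informally, the result is as follows.
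\begin{itemize}
\item If every function expressible from $\F$ is an orthogonal direct sum of triangles, then $\Hol(\F)$ is in \FP.
\item Otherwise, it is \numP-hard to approximate the absolute value of the answer within a factor of two. Computing the answer exactly is \numP-hard even if only non-negative unary weights are used.
\end{itemize}
Only two mechanisms produce tractability, although they can be nested. Either a discrete \emph{label} is forced to agree throughout a connected instance, or the instance falls apart into paths and cycles of \emph{wires}. We also give an algorithm that places a given $\F$ in one of the two cases.

Two questions remain outside the theorem. It does not cover complex languages that fail to be closed under conjugation, so it does not subsume \cite{CLX2} or~\cite{CI2}. Also, its approximation hardness uses negative weights, so it does not determine the complexity of the middle class of~\cite{CDG}. For that class, see the recent subexponential algorithm of Liu and Yin~\cite{LY}.

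\subsection{Previous work}

Our hardness proof (Section~\ref{sec:hard}) does not use any earlier Holant dichotomy. It reduces directly from counting perfect matchings, and it borrows two tools.
\begin{itemize}
\item The Perron--Frobenius theorem of Evans and H{\o}egh-Krohn~\cite{EH} makes a long chain of gadgets act as a very weak edge. Our comparison of two irreducible blocks resembles the uniqueness argument for matrix product states~\cite{PVWC}.
\item An approximation oracle can locate the root of an affine function, and so can compute ratios of partition functions. We take this idea from Goldberg and Jerrum~\cite{GJ} and Goldberg and Guo~\cite{GG}.
\end{itemize}

Decompositions into direct sums of pairwise factors occur in the work of Bravyi and Vyalyi on commuting Hamiltonians~\cite{BV}. Zou, Siva, Soejima, Mong and Zaletel~\cite{ZSS} studied them under the name ``sums of triangle states''. We use the notion but none of their results. Our contribution is to show that it is exactly what separates easy problems from hard ones. The passage from three groups of arguments to arbitrary instances (Sections \ref{sec:labels}--\ref{sec:easy}) plays the role that the passage from weak log-modularity to balance plays in~\cite{CDG}.

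\subsection{Preliminaries and statement of results}

Let $V=\mathbb{C}^D$, with its standard Hermitian inner product. A function $T\colon D^k\to\mathbb{C}$ is a tensor in $V^{\otimes k}$, and its arguments are called \emph{legs}. We regard a tensor as an operator by declaring some legs to be inputs. The operator, Frobenius and trace norms are written $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$.

A \emph{language} is a finite set $\F$ of functions with algebraic values. It is \emph{self-conjugate} if $T\in\F$ implies $\overline T\in\F$. All languages in this paper are self-conjugate. A \emph{network} is a graph, possibly with loops and parallel edges, in which each vertex $v$ carries a function $T_v$ whose legs are matched with the ends of edges at $v$.

\begin{description}\itemsep0pt
\item[\it Name] $\Hol(\F)$.
\item[\it Instance] A network with edge set $E$, in which each $T_v$ belongs to $\F$ or is an explicitly given unary function $D\to\mathbb{Q}(i)$.
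\item[\it Output] The value $Z=\sum_{x\in D^E}\prod_v T_v(x)$, where $T_v$ reads the edges at $v$.
\end{description}

We call $\F$ \emph{hard} if it is \numP-hard, under polynomial-time Turing reductions, to find a rational number between $|Z|/2$ and $2|Z|$. Taking disjoint copies of an instance shows that the constant $2$ is immaterial.

A \emph{gadget} is a network with dangling edges. It represents a tensor with one leg for each dangling edge. The \emph{clone} $\CC=\langle\F\rangle$ consists of the tensors represented by gadgets over $\F$, binary equality and all complex unary functions. It is closed under conjugation. To \emph{pin} a leg is to attach a unary function to it.

Given a tensor $T$ and a set $A$ of its legs, join $T$ to $\overline T$ along all the other legs. The result is a positive semidefinite operator $\rho_A$, which lies in $\CC$ if $T$ does. Its range is the \emph{support} of $A$. We use the same letter for a leg, or a set of legs, and its support.

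A non-zero tensor is \emph{prime} if it is not a product of tensors on two disjoint non-empty sets of legs. Every factor of a non-zero member of $\CC$ is in $\CC$, since we can pin the other legs. We write $T=\bigoplus_\gamma T_\gamma$ if $T$ is the sum of non-zero tensors $T_\gamma$ whose supports are pairwise orthogonal on every leg.

\begin{definition}
Partition the legs of $T$ into three groups with supports $A$, $B$ and $C$. We call $T$ a \emph{triangle} if there are unitary identifications
\[
A=M\otimes N,\qquad B=B'\otimes B'',\qquad C=C'\otimes C''
\]
under which $T=\alpha\otimes\beta\otimes\kappa$, where $\alpha\in M\otimes B'$, $\beta\in N\otimes C'$ and $\kappa\in B''\otimes C''$. Factors of dimension one are allowed. A \emph{direct sum of triangles} is a sum of triangles whose supports are pairwise orthogonal in each of the three groups.
\end{definition}

\begin{definition}
$\F$ is \emph{triangular} if every $T\in\langle\F\rangle$ is a direct sum of triangles for every partition $(A,B,C)$ of its legs in which $A$ is a single leg.
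\end{definition}

\begin{theorem}\label{thm:main}
Let $\F$ be a self-conjugate language on any finite domain.
\begin{enumerate}
\item If $\F$ is triangular, then $\Hol(\F)$ is in \FP.
\item If $\F$ is not triangular, then it is hard. For real-valued $\F$, this holds even when the unary functions are rational-valued.
\item If $\F$ is not triangular, then computing $Z$ exactly is \numP-hard even when the unary functions take non-negative rational values.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $\F$ be a real-valued language on any finite domain, and consider $\nCSP(\F)$ with arbitrary rational unary weights. If $\F\cup\{\EQ_3\}$ is triangular, the problem is in \FP. Otherwise, approximating $|Z|$ within a factor of two is \numP-hard.
\end{corollary}

Parts 2 and 3 of the theorem are proved in Section~\ref{sec:hard}, and part~1 in Section~\ref{sec:easy}. Section~\ref{sec:alg} shows that the classification is effective.

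Both halves of the proof use the following gadget. Let $A=\bigoplus_\gamma A_\gamma$ be an orthogonal decomposition of a subspace of $V$ into at least two non-zero parts. A \emph{copy gate} for it is an operator $\sum_\gamma W_\gamma\otimes W_\gamma$, where $W_\gamma$ is positive semidefinite with range $A_\gamma$. We picture it as two lines that are forced to carry the same $\gamma$.

\begin{observation}\label{obs:copy}
A copy gate and unary functions express each of the tensors
\[
\sum_\gamma W_\gamma\otimes z_\gamma,\qquad
\sum_\gamma z^{(1)}_\gamma\otimes\dots\otimes z^{(k)}_\gamma,\qquad
\sum_{\gamma\in S}W_\gamma .
\]
Here $S$ is any set of indices. Each family of vectors is arbitrary, subject to lying in the spaces $A_\gamma$ or lying in the spaces $\overline{A}_\gamma$.

For the first tensor, pin one end of the second line, using the invertibility of $W_\gamma$ on $A_\gamma$. For the second, compose $k$ such gadgets along the first line and pin both of its ends. For the third, pin both ends of the second line.
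\end{observation}

\section{Hardness results}\label{sec:hard}

Call a tensor \emph{realisable} if, given $k$, we can construct in time polynomial in $k$ a gadget over $\F$ and $\mathbb{Q}(i)$-valued unary functions that represents it to within $2^{-k}$. Algebraic unary functions are realisable.

In a network of polynomial size, errors at the vertices are amplified by at most $2^{\mathrm{poly}}$. A reduction may therefore use any fixed finite set of realisable tensors, and unary functions computed to any required precision, at the cost of an exponentially small additive error. In particular, gadgets over realisable tensors are realisable. So is the limit of any polynomial-time constructible sequence of such gadgets that converges exponentially fast.

\begin{lemma}\label{lem:match}
Let $\Lambda$ be a realisable positive semidefinite operator with algebraic entries, and let $H$ be an invariant subspace. Suppose that the largest eigenvalue of $\Lambda$ on $H$ is simple, with a realisable unit eigenvector $s$. Suppose that the second largest is non-zero, with eigenspace $E$.

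Let $G_x=G+xG'$ be trilinear forms that vanish when any argument is orthogonal to $H$. Assume that they are obtained from one realisable tensor by pinning a leg to $b+xb'$, and that all these data are algebraic. If
\[
G(s,s,s)=0,\qquad G'(s,s,s)=1,
\]
and none of $G(\cdot,s,s)$, $G(s,\cdot,s)$ and $G(s,s,\cdot)$ vanishes on $E$, then $\F$ is hard.
\end{lemma}

\begin{proof}
Scale $\Lambda$ so that its two largest eigenvalues on $H$ are $1$ and $\mu$. Let $w_1,w_2,w_3>0$ be the squared norms of the three linear forms restricted to $E$. Let $\Gamma$ be an $n$-vertex bipartite graph whose edges are properly coloured with $\{1,2,3\}$. For real vertex weights $x_v$, put
\[
M_\Gamma(x)=\sum_{\text{matchings }S}\ \prod_{e\in S}w_{\mathrm{colour}(e)}\prod_{v\text{ missed by }S}x_v .
\]

\emph{Approximating $|M_\Gamma|$.}
Set $\varepsilon=\mu^k$. Place $G_{\varepsilon x_v}$ at each left vertex and its conjugate at each right vertex. For each edge of colour $j$, join the $j$th arguments at its ends by $\Lambda^{2k}$. Attach $s$, or $\overline s$, to the unused arguments. On $H$ we have
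\[
\Lambda^{2k}=ss^*+\varepsilon^2\big(P_E+O(\eta^k)\big)
\]
for some $\eta<1$, where $P_E$ is the orthogonal projection onto $E$.

Expand the network according to the set $S$ of edges that take the second term. Each vertex missed by $S$ contributes $\varepsilon x_v$. The resulting power of $\varepsilon$ is $2|S|$ plus the number of missed vertices. This is at least $n$, with equality exactly when $S$ is a matching. Hence
\[
\varepsilon^{-n}Z=M_\Gamma(x)+O\big(2^{O(n)}(1+\|x\|)^n(\varepsilon+\eta^k)\big).
\]
So the oracle approximates $|M_\Gamma(x)|$ within a factor of $4$, apart from an additive error that we can make exponentially small.

\emph{Computing $M_\Gamma(0)$.}
Give all vertices except $v$ a weight $t\in(0,1)$. Then $M_\Gamma=m\cdot(x_v-\xi)$, where $m=M_{\Gamma-v}(t,\dots,t)\ge t^n$ and $-2^{O(n)}t^{-n}\le\xi\le0$.

Given an interval containing $\xi$, divide it into $100$ equal steps and query all the division points. The point with the smallest answer is within nine steps of $\xi$, so the interval shrinks by a factor of at least $5$. Repeating this finds the ratio $M_\Gamma/M_{\Gamma-v}=t-\xi$ at $x_v=t$ to exponential precision.

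Deleting the vertices one at a time gives $M_\Gamma(t,\dots,t)$. Taking $t$ exponentially small gives $M_\Gamma(0)$ to exponential precision.

\emph{Removing the weights.}
Counting perfect matchings in cubic bipartite graphs is \numP-hard~\cite{DL}. Take such a graph with $h$ vertices on each side, and partition its edges into three perfect matchings. Replace each vertex by a path $p_1r_1p_2r_2p_3$ with edge colours $2,3,2,3$. An original edge in the $j$th matching receives colour $1$, and joins $p_j$ on the left to $p_{4-j}$ on the right.

In a perfect matching of the new graph $\Gamma$, exactly one $p_j$ in each path is matched externally. The rest of that path then has weight $w_2^{j-1}w_3^{3-j}$. Thus $M_\Gamma(0)$ is $(w_1w_2^2w_3^2)^h$ times the number of perfect matchings of the original graph.
\end{proof}

We now extract such an operator from an arbitrary tensor. Let $T$ be a non-zero tensor represented by a gadget with algebraic unary functions, and let $(A,B,C)$ be a partition of its legs in which $A$ is a single leg. Write $T=\sum_cT_c\otimes e_c$, where $c$ ranges over the assignments to $C$. Regard each $T_c$ as a matrix with rows indexed by $A$ and columns indexed by $B$. Define
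\[
\Phi(X)=\sum_cT_c^*XT_c,\qquad
\Lambda(X)=\Phi^*\Phi(X)=\sum_{c,d}(T_cT_d^*)\,X\,(T_cT_d^*)^* .
\]
The operator $\Lambda$ is positive semidefinite for the Frobenius inner product. It is represented by two copies of $T$ and two of $\overline T$.

The set of matrices $T_cT_d^*$ is closed under adjoints. So $A$ is an orthogonal sum $\bigoplus_iN_i$ of minimal invariant subspaces, which we choose to be algebraic. The operator $\Lambda$ preserves each space $\Hom(N_j,N_i)$. Let $\Phi_{ij}$ and $\Lambda_{ij}$ be the restrictions of $\Phi$ and $\Lambda$ to this space, and put $\lambda_i=\|\Lambda_{ii}\|$.

We use the following theorem~\cite{EH}. If non-zero matrices $K_l$ have no common invariant subspace except the two trivial ones, then the spectral radius of $X\mapsto\sum_lK_lXK_l^*$ is a simple eigenvalue with a positive definite eigenvector. So $\lambda_i$ is a simple eigenvalue of $\Lambda_{ii}$. Its unit eigenvector $s_i$ is positive definite on $N_i$.

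\begin{lemma}\label{lem:one}
If some $\Lambda_{ii}$ has rank at least two, then $\F$ is hard.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:match} with $H=\End(N_i)$ and $s=s_i$. For non-zero $a\in N_i$, the sequence $\lambda_i^{-k}\Lambda^k(aa^*)$ converges exponentially fast to a positive multiple of $s$. So $s$ is realisable. Put
\[
G_x(X_1,X_2,X_3)=(b+xb')^*\,sX_1sX_2sX_3s\,a ,
\]
with $a,b,b'\in N_i$ to be chosen.

Take a non-zero $w$ in the second eigenspace. It is not a multiple of $s$, so none of the matrices $s^{2j-1}ws^{7-2j}$, for $j=1,2,3$, is a multiple of the invertible matrix $s^7$. For generic $a$, none of them maps $a$ to a multiple of $s^7a$. A generic $b$ orthogonal to $s^7a$ then makes $G(s,s,s)$ zero and makes $G(w,s,s)$, $G(s,w,s)$ and $G(s,s,w)$ non-zero. Finally, choose $b'$ with $b'^*s^7a=1$.
\end{proof}

\begin{lemma}\label{lem:two}
If $\Lambda_{11}$ and $\Lambda_{22}$ have rank one and $0<\|\Lambda_{12}\|<\sqrt{\lambda_1\lambda_2}$, then $\F$ is hard.
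\end{lemma}

\begin{proof}
Note that $\|\Lambda_{21}\|=\|\Lambda_{12}\|$. Choose $a_i\in N_i$ with $a_i^*s_ia_i=1$, for $i=1,2$. Applying $\Lambda^k$ to
\[
\Big(\sum_it_i\lambda_i^{-k/2}a_i\Big)\Big(\sum_i\lambda_i^{-k/2}a_i\Big)^*
\]
gives $R=t_1s_1+t_2s_2$, with an error that decays exponentially in $k$. So we can use $R$ for any coefficients $t_i$ of polynomial size.

With $t_i=\lambda_i^{-k/4}$, the maps $X\mapsto R\Lambda^k(RXR)R$ converge exponentially fast to
\[
X\mapsto\sum_i\tr(s_i^3X)\,s_i^3 .
\]
After reordering its legs, this limit is the copy gate $\sum_is_i^3\otimes s_i^3$ for $N_1\oplus N_2$. Observation~\ref{obs:copy} is therefore available.

Choose unit vectors $x_i\in N_i$ with $\Lambda(x_1x_2^*)\ne0$, and let $J_{ij}=\langle x_ix_j^*,\Lambda^k(x_ix_j^*)\rangle$. Then
\[
J_{ii}=\lambda_i^k(x_i^*s_ix_i)^2,\qquad 0<J_{12}=J_{21}\le\|\Lambda_{12}\|^k .
\]
Fix $k$ large enough that $J$ is positive definite. Attaching two ternary tensors from Observation~\ref{obs:copy} to $\Lambda^k$ realises the operator $\sum_{i,j}J_{ij}x_ix_j^*$.

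We apply Lemma~\ref{lem:match} to this operator, on the span of $x_1$ and $x_2$. Its leading eigenvector $s$ has positive coordinates $s(1)$ and $s(2)$ in this basis. The forms
\[
G_x(u,v,w)=(1+x)\frac{u(1)v(1)w(1)}{s(1)^3}-\frac{u(2)v(2)w(2)}{s(2)^3}
\]
come from Observation~\ref{obs:copy} and satisfy the hypotheses.
\end{proof}

\begin{theorem}\label{thm:hard}
If $\F$ is not triangular, then it is hard.
\end{theorem}

\begin{proof}
For a fixed gadget, failing to be a direct sum of triangles is a first-order condition over the reals on the entries of its unary functions. By Tarski's transfer principle, there is therefore a witness $T$ with algebraic unary functions. Suppose that neither Lemma~\ref{lem:one} nor Lemma~\ref{lem:two} applies to it. We show that $T$ is a direct sum of triangles, which is a contradiction.

Let $T^i$ be the projection of $T$ onto $N_i$ on the leg $A$, and let $B_i$ be its support on $B$. Invariance of the $N_i$ gives $T^i_c(T^j_d)^*=0$ for $i\neq j$, so the $B_i$ are pairwise orthogonal.

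Now regard $T^i$ as a matrix with columns indexed by $C$ and range in $N_i\otimes B_i$. The entries of $T^i(T^j)^*$ are those of $\Phi_{ij}$, rearranged and conjugated. Thus
\begin{equation}\label{eq:norm}
\|\Lambda_{ij}\|^{1/2}=\max_{\|X\|_2=\|Y\|_2=1}\big|\tr\big((X\otimes Y)^*\,T^i(T^j)^*\big)\big| .
\end{equation}
Since $\Phi_{ii}$ has rank one, $T^i(T^i)^*=\sigma_i\otimes\tau_i$ for positive definite operators on $N_i$ and $B_i$. Moreover, $\lambda_i=\|\sigma_i\|_2^2\|\tau_i\|_2^2$. The polar decomposition gives
\[
T^i=(\sigma_i^{1/2}\otimes\tau_i^{1/2})\,U_i^*
\]
for an isometry $U_i$ defined on $N_i\otimes B_i$. This exhibits $T^i$ as a triangle.

Take $i\ne j$. If $\Lambda_{ij}=0$, then $T^i$ and $T^j$ have orthogonal supports on $C$. Otherwise $\|\Lambda_{ij}\|\ge\sqrt{\lambda_i\lambda_j}$. Let $X$ and $Y$ attain the maximum in~\eqref{eq:norm}, and put
\[
X'=\sigma_i^{1/2}X\sigma_j^{1/2},\qquad Y'=\tau_i^{1/2}Y\tau_j^{1/2},\qquad\Omega=U_i^*U_j .
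\]
As $\Omega$ is a contraction, the maximum satisfies
\[
|\tr((X'\otimes Y')^*\Omega)|\le\|X'\|_1\|Y'\|_1 .
\]
Let $U$ be the partial isometry in the polar decomposition of $X'$. Two applications of the Cauchy--Schwarz inequality give
\[
\|X'\|_1^2=|\tr(U^*X')|^2\le\tr(\sigma_iU\sigma_jU^*)\le\|\sigma_i\|_2\|U\sigma_jU^*\|_2\le\|\sigma_i\|_2\|\sigma_j\|_2 .
\]
The same holds for $Y'$, with polar part $U'$. Together these bounds give $\|\Lambda_{ij}\|\le\sqrt{\lambda_i\lambda_j}$, so equality holds in all of them.

It follows that $U$ and $U'$ are unitary, that $U\sigma_jU^*$ is a multiple of $\sigma_i$, and that $U'\tau_jU'^*$ is a multiple of $\tau_i$. In particular, $X'\otimes Y'$ is invertible, so $\Omega$ equals $U\otimes U'$ up to a phase. Hence $U_j=U_i\Omega$, and $T^j$ is a scalar multiple of $(U\otimes U')^*T^i$.

Group the indices according to the support of $T^i$ on $C$. Different groups have orthogonal supports on all of $A$, $B$ and $C$. Within one group, the unitaries just found identify the sum of the $T^i$ with $(\sum_i\kappa_i\,e_i\otimes e_i)\otimes T^{i_0}$. Here the $\kappa_i$ are scalars, $i_0$ is any member of the group, and the first factor joins $A$ to $B$. This is a triangle.
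\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts 2 and 3]
It remains to restrict the unary functions.

For part 3, write each of the $m$ unary functions in an instance as $u_0+zu_1+z^2u_2+z^3u_3$ evaluated at $z=i$, where the $u_j$ are non-negative and rational. Then $Z$ is a polynomial in $z$ of degree at most $3m$. We can interpolate it from its values at positive integers.

For part 2, let $\F$ be real-valued, and suppose that we have an approximation oracle for rational unary functions. Write the unary functions of a general instance as $a_l+ib_l$. Let $f(z_1,\dots,z_m)$ be its value when they are replaced by $a_l+z_lb_l$, and put $p(z)=f(z,\dots,z)$. We must estimate $|p(i)|$.

The values that we consider lie in a fixed number field and have polynomial size. So the non-zero ones have absolute value between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$. The oracle detects the zeros of $f$ at rational points. On a line parallel to an axis, $f$ is real and affine. One query at a distant point tests whether it is constant there. If it is not, the search in Lemma~\ref{lem:match} locates its root. So we can find the ratio of two non-zero values on such a line to exponential precision.

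If $p$ vanishes at $0,\dots,m$, then it vanishes identically. Otherwise, fix an integer $z_0$ with $p(z_0)\neq0$. Each polynomial $z\mapsto f(z,\dots,z,z_0,\dots,z_0)$ is non-zero, so we can find $m+1$ small integers $z$ at which none of them vanishes. Changing one coordinate at a time gives $p(z)/p(z_0)$ at these integers. Interpolation gives $p(i)/p(z_0)$ to exponential precision, and the oracle estimates $|p(z_0)|$.
\end{proof}

\section{Labels and wires}\label{sec:labels}

In this section and the next, $\F$ is triangular. We first study the subspaces of $V$ that can occur as supports. Every property defined here passes from a subspace to its conjugate.

\begin{lemma}\label{lem:obstruction}
Suppose that $x_1\otimes y_1\otimes c_1+x_2\otimes y_2\otimes c_2\in\CC$, where the $x_l$ occupy one leg and each of the three pairs is linearly independent. Then $c_1\perp c_2$.
\end{lemma}

\begin{proof}
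All three supports have dimension two. The product of the dimensions of the supports of a triangle is a square, so the tensor is not a triangle. It is therefore a direct sum of two product tensors. The only product tensors in the span of $x_1\otimes y_1$ and $x_2\otimes y_2$ are multiples of these two. So the direct sum is the given one.
\end{proof}

\begin{definition}
Let $A$ be a subspace of $V$ of dimension at least two.
\begin{itemize}
\item A \emph{label system} on $A$ is a decomposition $A=\bigoplus_\gamma A_\gamma$ that has a copy gate in $\CC$. If there is one, $A$ is \emph{labelled}. A label system is \emph{minimal} if no label system on $A$ has fewer parts.
\item $A$ is \emph{free} if $\CC$ contains every operator on $A$ of rank at most two.
\item $A$ is \emph{composite} if it has a unitary factorisation $M\otimes N$, with both dimensions at least two, such that $\CC$ contains an operator $S=\iota\otimes\iota'$. Here $\iota\colon M\to V$ and $\iota'\colon N\to V$ are injective, and $S$ vanishes on $A^\perp$.
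\item $A$ is \emph{wired} if it is free or composite.
\end{itemize}
\end{definition}

In the composite case, $\iota M$ and $\iota'N$ are free. Indeed, applying $S$ to unary functions gives every matrix $v\in\iota M\otimes\iota'N$. The products $vv'^*$ include all operators on $\iota M$ of rank at most two, and $\iota'N$ is similar.

If the support $A$ of a leg of a member of $\CC$ is free, we put $S=\rho_A$ and regard $A$ as its own single factor. So every wired support has a \emph{splitting map} $S\in\CC$, which is a tensor product of isomorphisms from its factors onto free subspaces.

For $T\in\CC$, a leg $A$ and a set $B$ of other legs, define
\[
\NN(B)=\big\{\tr_B\!\big(\rho_{A\cup B}(1\otimes Y)\big)\,\rho_A^{-1}\ :\ Y\text{ is an operator on }B\big\}\subseteq\End(A),
\]
where $\tr_B$ is the partial trace. We call $A$ and $B$ \emph{uncorrelated} if $\rho_{A\cup B}$ is a multiple of $\rho_A\otimes\rho_B$. This holds exactly when $\NN(B)$ consists of scalars.

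\begin{lemma}\label{lem:gate}
Write a non-zero $T\in\CC$ as a direct sum of triangles for $(A,B,C)$. Let $A=\bigoplus_\gamma M_\gamma\otimes N_\gamma$ be the resulting decomposition of the leg $A$.
\begin{enumerate}
\item $\NN(B)=\bigoplus_\gamma\End(M_\gamma)\otimes1$, and $\NN(C)$ is its commutant.
\item If there are at least two summands, they form a label system on $A$.
\item If there is one summand and both of its factors have dimension at least two, then $A$ is composite with these factors.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the triangles be $\alpha_\gamma\otimes\beta_\gamma\otimes\kappa_\gamma$, with $\|\kappa_\gamma\|_2=1$. Let $R_\gamma$ and $\sigma_\gamma$ be the operators $\rho$ of $\alpha_\gamma$ on $M_\gamma$ and of $\beta_\gamma$ on $N_\gamma$. Put $W_\gamma=R_\gamma\otimes\sigma_\gamma$. Then $\rho_A=\bigoplus_\gamma W_\gamma$, and the partial traces that define $\NN(B)$ range over $\bigoplus_\gamma\End(M_\gamma)\otimes\sigma_\gamma$. This and the symmetric calculation prove part~1.

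With $T_c$ as in Section~\ref{sec:hard}, the clone contains
\[
K=\sum_{c,d}T_cT_d^*\otimes T_dT_c^*=\sum_\gamma k_\gamma\,(W_\gamma\otimes W_\gamma)\,\Sigma_\gamma .
\]
Here $k_\gamma>0$, and $\Sigma_\gamma$ exchanges the two copies of $N_\gamma$. Since $\Sigma_\gamma$ commutes with $W_\gamma\otimes W_\gamma$, the operator $K^2$ is a copy gate in the situation of part~2.

For part 3, pin the second input of $K$ to a non-zero vector $m_0\otimes n_0$. Up to a scalar, this gives
\[
m\otimes n\mapsto(Rm\otimes\sigma n_0)\otimes(Rm_0\otimes\sigma n),
\]
which has the required form.
\end{proof}

\begin{lemma}\label{lem:monomial}
Let $(A_\gamma)$ be a minimal label system on $A$, and let $(A'_\delta)$ be any label system on $A'$. Write $P_\gamma$ and $P'_\delta$ for the orthogonal projections. Let $X\in\CC$ be a matrix such that no row or column of the block matrix $(P'_\delta XP_\gamma)$ is zero. Then either this block matrix has rank one, or each of its block rows has exactly one non-zero block.
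\end{lemma}

\begin{proof}
Choose $x_\gamma\in A_\gamma$ and $y_\delta\in A'_\delta$. By Observation~\ref{obs:copy}, $Q=\sum_\delta y_\delta y_\delta^*$ is in $\CC$. For generic choices, all the vectors $c_\gamma=QXx_\gamma$ are non-zero. Observation~\ref{obs:copy} and Lemma~\ref{lem:obstruction} show that any two of them are parallel or orthogonal.

Rescale the $x_\gamma$ so that the $c_\gamma$ are unit vectors and parallel ones are equal. Join $\sum_\gamma W_\gamma\otimes c_\gamma\in\CC$ to its conjugate along the last leg. This gives $\sum_\Gamma W_\Gamma\otimes W_\Gamma$, where $\Gamma$ ranges over the classes of parallel vectors and $W_\Gamma=\sum_{\gamma\in\Gamma}W_\gamma$. By minimality, the $c_\gamma$ are either all parallel or pairwise orthogonal.

Each alternative is a real algebraic condition on $(x_\gamma)$ and $(y_\delta)$, and together they cover a dense set. So one of them holds identically.

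If orthogonality holds identically, scale the $y_\delta$ independently. We find that no block row has two non-zero blocks.

Suppose instead that the $c_\gamma$ are always parallel. Then all block columns have the same pattern of zeros, so every block is non-zero. For $x$ and $x'$ in different parts of $A$, and for $\delta\ne\delta'$, the vanishing of the $2\times2$ minors gives
\[
P'_\delta Xx\otimes P'_{\delta'}Xx'=P'_\delta Xx'\otimes P'_{\delta'}Xx .
\]
For generic $x$ and $x'$, all four vectors are non-zero. So the projections of $Xx$ and $Xx'$ onto $A'$ are parallel, and the rank is one.
\end{proof}

Taking $X$ to be the identity shows that the minimal label system on $A$ is unique, and that every label system on $A$ refines it.

\begin{lemma}\label{lem:exclusive}
\mbox{}
\begin{enumerate}
\item Let $(A_\gamma)$ be a label system on $A$, and let $X\in\CC$ map $A$ into a tensor product of free subspaces. Then $X$ has rank at most one on $A$, or it vanishes on all but one of the $A_\gamma$.
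\item No subspace is both labelled and wired.
\item No free subspace is composite.
\end{enumerate}
\end{lemma}

\begin{proof}
If part 1 fails, there are $x_1$ and $x_2$ in different parts of $A$ whose images $u_1$ and $u_2$ are independent. Apply an operator $Y_l$ of rank at most two to each free leg, and write $Y=\bigotimes_lY_l$.

For some such $Y$, the vectors $Yu_1$ and $Yu_2$ are independent, because two suitable product functionals distinguish $u_1$ from $u_2$. For some such $Y$ they are not orthogonal, because the operators $Y^*Y$ span all operators on the product. Both properties therefore hold for generic $Y$. This contradicts Observation~\ref{obs:copy} and Lemma~\ref{lem:obstruction}.

For part 2, apply part 1 to the identity if the subspace is free, and to $S$ if it is composite.

For part 3, suppose that $A=M\otimes N$ is both free and composite. Then $\CC$ contains $\sum_{l=1,2}(m_l\otimes n_l)c_l^*$ for arbitrary $m_l\in M$, $n_l\in N$ and $c_l\in A$. Choose each of the three pairs to be independent, with $c_1\not\perp c_2$. Applying $S$ contradicts Lemma~\ref{lem:obstruction}.
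\end{proof}

\section{Prime functions}\label{sec:prime}

We now pass from three groups of legs to individual legs. The \emph{correlation graph} of a tensor has its legs as vertices, with two legs adjacent if they are correlated. In general, a prime tensor can have an empty correlation graph. We show that this cannot happen in $\CC$.

Call a subspace $A$ of dimension at least two \emph{rigid} if the algebras $\NN(B)\neq\End(A)$ all lie in one proper subspace of $\End(A)$. Here we consider the algebras arising from all members of $\CC$ that have a leg with support $A$.

\begin{lemma}\label{lem:connected}
Let $T\in\CC$ be prime. Suppose that every subspace of dimension at least two in the support of a leg of $T$ is rigid. Then the correlation graph of $T$ is connected.
\end{lemma}

\begin{proof}
We prove two claims for all non-zero tensors in $\CC$ that satisfy the rigidity hypothesis. Pinning preserves this hypothesis.

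\emph{Claim 1. If a leg $A$ is uncorrelated with a leg $j$, and also with a set $B$ of legs, then it is uncorrelated with $B\cup\{j\}$.}

We may assume that $\dim A\ge2$ and $j\notin B$. Let $C$ be the set of remaining legs. Pin $j$ to $u$, and write $\NN_u$ for the algebras of the resulting tensor when it is non-zero. As $A$ and $j$ are uncorrelated, pinning changes $\rho_A$ only by a scalar.

The operators $uu^*$ span all operators on $j$. So the spaces $\NN_u(C)$ span $\NN(C\cup\{j\})$. This is the commutant of $\NN(B)$, and hence is $\End(A)$. By rigidity, $\NN_u(C)=\End(A)$ for some $u$. This is a maximal-rank condition, so it holds for a dense set of $u$.

For those $u$, the algebra $\NN_u(B)$ consists of scalars. The pinned tensor then has $\rho_{A\cup B}=\rho_A\otimes\tau_u$ for some $\tau_u$. By continuity this holds for all $u$. Taking linear combinations of the $uu^*$ proves the claim.

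\emph{Claim 2. If the legs are partitioned into $K$ and $L$, and no leg in $K$ is correlated with a leg in $L$, then $\rho_L$ has rank one.}

We use induction on $|K|$. The case $K=\emptyset$ is trivial. By Claim~1, each leg in $K$ is uncorrelated with $L$, and each leg in $L$ is uncorrelated with $K$. Pin one leg of $K$ so that the result is non-zero. The first fact shows that $\rho_L$ changes only by a scalar. The second shows that each leg in $L$ remains uncorrelated with the rest of $K$. So the inductive hypothesis applies.

If $\rho_L$ has rank one, then $T$ factors across $(K,L)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:free}
\mbox{}
\begin{enumerate}
\item If each leg of $T\in\CC$ is supported in a free subspace, then $T$ is a product of tensors of arity at most two.
\item Let $A$ and $A'$ be composite, and let $Y\in\CC$ map $A$ isomorphically onto $A'$. Then $Y$ is a tensor product of isomorphisms between their factors, in one of the two possible orders.
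\item Every subspace of dimension at least two is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
A subspace of dimension at least two in a free space is free. By Lemma~\ref{lem:exclusive}, it is neither labelled nor composite. By Lemma~\ref{lem:gate}, its only proper algebra consists of the scalars, so it is rigid.

Now consider a prime factor of $T$ with at least two legs. By Lemma~\ref{lem:connected}, it has correlated legs $i$ and $j$. Decompose it into triangles with respect to $i$, $j$ and the other legs. There is just one triangle, and the supports of both $i$ and $j$ are used entirely by the factor joining them. So the prime factor has only these two legs. This proves part~1.

For part 2, let $S$ and $S'$ be the splitting maps. The tensor $S'YS^*$ has four legs, each with free support. By part~1 it is a product of tensors of arity at most two. It is invertible between its supports, and all four dimensions are at least two. So it consists of two binary factors, each joining an input to an output. The same is then true of $Y$.

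For part 3, first let $A$ be labelled. Then it is not composite. By Lemma~\ref{lem:gate}, each proper algebra either consists of scalars or is block diagonal for some label system. In both cases it is block diagonal for the minimal system.

If $A$ is not labelled, each proper algebra consists of scalars or has the form $\End(M)\otimes1$ for a composite structure on $A$. By part~2 with $Y$ the identity, that structure is unique up to the order of its factors. So all proper algebras lie in the proper subspace $\End(M)\otimes1+1\otimes\End(N)$.
\end{proof}

\begin{theorem}\label{thm:prime}
Let $T\in\CC$ be prime, with at least three legs. One of the following holds.
\begin{enumerate}
\item Every leg has labelled support, and $T=\bigoplus_\gamma T_\gamma$. On each leg, the supports of the $T_\gamma$ form the minimal label system.
\item Every leg has wired support. When each leg is replaced by its factors, $T$ is a product of tensors of arity at most two.
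\end{enumerate}
\end{theorem}

\begin{proof}
Let $i$ and $j$ be correlated legs, with supports $A_i$ and $A_j$. Decompose $T$ into triangles with respect to $i$, $j$ and the other legs. If there are several triangles, both supports are labelled, by Lemma~\ref{lem:gate}.

If there is one triangle, the factor joining $i$ to $j$ is non-trivial. It cannot use the whole of both supports, because $T$ is prime. So one support, say $A_i=M\otimes N$, is composite. Either $A_j$ is composite too, or it is used entirely by the factor joining it to $M$. In the latter case, apply the splitting map to $i$, and pin all legs other than $j$ and the one carrying $\iota M$. This gives a matrix $Y\in\CC$ that maps a free subspace isomorphically onto $A_j$. The products $YXY^*$, with $X$ of rank at most two, show that $A_j$ is free. So both supports are wired.

The correlation graph is connected, by Lemmas \ref{lem:connected} and~\ref{lem:free}. By Lemma~\ref{lem:exclusive}, either all supports are labelled or all are wired. In the wired case, apply the splitting map to every leg and use Lemma~\ref{lem:free}(1).

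In the labelled case, again take correlated legs $i$ and $j$. Let $P_\gamma$ be the projections of the minimal system on $A_i$, and let $T_\gamma$ be the result of applying $P_\gamma$ to leg $i$. The triangle decomposition refines this system. So the $T_\gamma$ have orthogonal supports on $j$.

Join $T$ to $\overline T$ along all legs except $j$, inserting $W_\gamma$ on the edge for $i$. The result is positive semidefinite, and its range is the support of $T_\gamma$ on $j$. Pass two such gadgets through the two lines of the copy gate for $A_i$. This produces a copy gate for these supports, so they form a label system on $A_j$.

By symmetry, the minimal systems on $A_i$ and $A_j$ have equally many parts. So the system just constructed is the minimal one on $A_j$, and the legs $i$ and $j$ determine the same summands $T_\gamma$. Connectivity extends this to all legs.
\end{proof}

\section{Tractability}\label{sec:easy}

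We collect what the algorithm needs into a finite object. If two legs have supports $A$ and $A'$, a matrix $X$ placed on an edge between them induces the bilinear form $(a,a')\mapsto a^{\mathrm t}Xa'$ on $A\times A'$.

\begin{definition}\label{def:scheme}
A \emph{scheme} for $\F$ consists of a finite set of non-zero tensors, called \emph{atoms}, and an algebraic set $\XX$ of matrices, with the following properties.
\begin{enumerate}
\item Every non-zero member of $\F$ is a scalar multiple of a product of atoms.
\item Every atom $T$ with at least three legs is assigned one of two types.
\begin{itemize}
\item A \emph{labelled} atom has a given decomposition $T=\bigoplus_\gamma T_\gamma$ with at least two summands. Each non-empty proper partial sum $T_S=\sum_{\gamma\in S}T_\gamma$ is a scalar multiple of a product of atoms.
\item For a \emph{wired} atom, the support of each leg is given as a tensor product of at most two spaces. On these factors, $T$ is a product of tensors of arity at most two.
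\end{itemize}
\item $\XX$ contains the identity and the binary atoms, and is closed under products and transposition.
\item For every $X\in\XX$ and every two legs of atoms of arity at least three, the induced form satisfies at least one of the following conditions.
\begin{enumerate}
\item It has rank at most one.
\item One of the atoms is labelled, and the form vanishes on the support of one of its summands. We call that label \emph{dead}.
\item Both atoms are labelled, and the form is block diagonal for some bijection between their labels.
\item Both atoms are wired, and the form is a product of tensors of arity at most two on the factors of the two supports.
\end{enumerate}
\end{enumerate}
\end{definition}

The \emph{size} of a tensor is the sum of the dimensions of the supports of its legs. Every factor of a proper partial sum $T_S$ has smaller size than $T$.

\begin{lemma}\label{lem:scheme}
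Every triangular language has a scheme.
\end{lemma}

\begin{proof}
Partial sums need not belong to $\CC$, so we work with a slightly larger class. Call $T$ \emph{available} if the following two conditions hold.
\begin{itemize}
\item $T$ is a member of $\CC$ or a direct summand of one.
\item $\CC$ contains a positive semidefinite matrix $Y$, whose range is the support of the first leg of $T$, such that $YT\in\CC$. Here $Y$ acts on the first leg.
\end{itemize}
Members of $\CC$ are available, with $Y=\rho_A$ for the first leg $A$. A proper factor of an available tensor belongs to $\CC$. To see this, pin the other legs of the member of $\CC$ containing $T$, using vectors conjugate to vectors in the supports of $T$. This kills the other summands.

Let $T$ be available and prime, with at least three legs. Theorem~\ref{thm:prime} applies to $YT$, which has the same supports as $T$.

In the wired case, either the first support is free, or $Y$ is a product of maps between its factors by Lemma~\ref{lem:free}(2). So $T$ is wired as in Definition~\ref{def:scheme}.

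In the labelled case, Lemma~\ref{lem:monomial} and the positivity of $Y$ show that $Y$ is block diagonal for the minimal system. So $T=\bigoplus_\gamma T_\gamma$, with the minimal system on every leg. Each $T_S$ is available. To check the second condition, take $W_S=\sum_{\gamma\in S}W_\gamma\in\CC$ and $Y'=YW_S^2Y$. Then $Y'$ has the required range, and $Y'T_S=YW_S^2(YT)\in\CC$.

Take as atoms the prime factors of the members of $\F$. Whenever an atom is labelled, add the prime factors of its non-empty proper partial sums. Sizes decrease, so the process ends. Properties 1 and 2 hold, and all binary atoms belong to $\CC$.

Every matrix $X\in\CC$ satisfies property 4. For two labelled supports, apply Lemma~\ref{lem:monomial} in both directions. For one labelled and one wired support, compose $X$ with the splitting map and apply Lemma~\ref{lem:exclusive}(1). For two wired supports, apply both splitting maps and use Lemma~\ref{lem:free}(1). In each case, we conjugate a support where necessary to regard the form as an operator.

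Finally, let $\XX$ be the Zariski closure of the monoid generated by the binary atoms and their transposes. It is closed under products and transposition. Each of conditions (a)--(d) defines an algebraic set, so property 4 passes to $\XX$.
\end{proof}

The \emph{shape} of a scheme is its discrete data. These are the number, arities and types of the atoms, the dimensions and factorisation patterns involved, and the number and degrees of the polynomials that define $\XX$. The existence of a scheme of a given shape is a first-order statement over the reals, with algebraic parameters. So a language that has a scheme has one whose entries lie in a number field.

\begin{theorem}\label{thm:easy}
If $\F$ has a scheme, then $\Hol(\F)$ is in \FP.
\end{theorem}

\begin{proof}
Fix a scheme over a number field. We may assume that the instance contains no zero function. We maintain a scalar multiplier and a network. Each vertex of the network is a unary function or an atom of arity at least three, and each edge carries a product of binary atoms and their transposes.

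Whenever we replace a vertex by a product of atoms, we absorb the binary atoms into the edges. Closed cycles of binary atoms are evaluated as traces. Matrices next to unary functions are absorbed into them, and two adjacent unary functions are contracted to a scalar.

Start by replacing every member of $\F$ by its atoms. Then apply the following rules to edges between vertices of arity at least three, for as long as possible.
\begin{itemize}
\item If the form on an edge is zero, return $0$. If it has rank one, cut the edge and put the two factors of the form on the two legs as unary functions.
\item If the form is non-zero and a labelled endpoint has a dead label, replace that endpoint by $T_S$, where $S$ is its set of live labels.
\end{itemize}
Both rules preserve the value. The first removes an edge between vertices of arity at least three, and the second reduces the total size of these vertices. So only linearly many steps occur.

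Now consider each connected component. By property 4, every remaining edge between vertices of arity at least three satisfies (c) or (d). So the atoms of arity at least three in the component are all labelled or all wired.

Suppose that they are wired. Replace every leg by its factors. The atoms and the edge forms become products of tensors of arity at most two, which we find by linear algebra. Each unary function acquires at most two legs. The component is now a disjoint union of paths and cycles, and we evaluate it by matrix multiplication.

Suppose that they are labelled. Each edge imposes a bijection between the labels at its ends. A label at one vertex therefore determines all the others, so at most $|D|$ labellings can contribute. For each consistent labelling, replace every atom by the selected summand and evaluate the result recursively. Add the answers.

The largest size of an atom of arity at least three decreases in each recursive call. So the depth of the recursion is bounded by a constant depending only on the scheme. Each component makes at most $|D|$ calls, and the number of legs on atoms never increases. The total number of arithmetic operations is therefore polynomial.

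It remains to bound the sizes of the numbers. Each edge matrix is a product of linearly many constant matrices. Each unary function is an input vector, a constant vector or a factor of a rank-one edge form, multiplied by one such product. Unary functions are never absorbed into labelled or wired atoms. So all numbers have polynomial size.
\end{proof}

Lemma~\ref{lem:scheme} and Theorem~\ref{thm:easy} prove part 1 of Theorem~\ref{thm:main}, which completes its proof.

\section{Algorithmic aspects}\label{sec:alg}

Triangularity is a condition on infinitely many gadgets. However, each side of the dichotomy has a finite witness.

\begin{theorem}
There is an algorithm that, given a finite domain and a self-conjugate language $\F$ on it, correctly makes one of the following deductions:
\begin{enumerate}
\item $\Hol(\F)$ is in \FP;
\item $\F$ is hard.
\end{enumerate}
\end{theorem}

\begin{proof}
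Run two searches in parallel. The first enumerates shapes, and tests whether $\F$ has a scheme of that shape. The second enumerates gadgets with unspecified unary functions, together with partitions of their legs in which the first group is a single leg. It tests whether some choice of the unary functions gives a tensor that is not a direct sum of triangles. Each test is a sentence in the first-order theory of the reals, and so is decidable~\cite{Tar}.

If the first search succeeds, deduction 1 is correct by Theorem~\ref{thm:easy}. If the second succeeds, deduction 2 is correct by Theorem~\ref{thm:hard}. By Lemma~\ref{lem:scheme}, at least one search succeeds.
\end{proof}

\end{document}
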